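\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title[Curvature integrals under K\"ahler collapse]{Scalar curvature integrals and singular sets under K\"ahler collapse}
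\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Yau's question on normalized scalar curvature integrals has a negative answer for Riemannian manifolds. We show that the answer is positive for K\"ahler manifolds. Every geodesic ball in a complete K\"ahler manifold of real dimension $n$ with nonnegative Ricci curvature satisfies
\[
 R^{2-n}\int_{B_R(p)}\Scal\dd V\leq C(n).
\]
Nothing is assumed about volume growth or the K\"ahler class. We also prove that the singular set of a collapsed K\"ahler Ricci limit space has uniformly bounded $(n-2)$-dimensional measure in unit balls, and that it carries all the curvature in the limit.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $(M^n,g)$ be a complete connected Riemannian manifold with $\Ric\geq0$, and let $B_R(p)$ be the open ball of radius $R$ about $p$. Seeking an analogue of the Cohn--Vossen inequality, Yau~\cite[Problem~9]{Yau} asked whether the scale invariant quantity
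\[
 \mathcal Q_{g,p}(R)=R^{2-n}\int_{B_R(p)}\Scal\dd V
\]
stays bounded as $R\to\infty$. Cheng~\cite{Cheng}, Hao--Zhu~\cite{HZ} and Xu~\cite{Xu} have shown that it need not. Their examples collapse at infinity.

The K\"ahler version of the problem is the case $k=1$ of a question of Yang~\cite[Question~1.2]{Yang}. Jiang--Liu~\cite{JL} settled it under Euclidean volume growth, by bounding $\int_{B_1}|\Ric|$ in terms of lower bounds for $\Ric$ and $\Vol B_1$. This leaves the collapsed case, which is where the Riemannian statement fails. We prove that the K\"ahler statement survives collapse.

\begin{theorem}\label{thm:main}
Let $M$ be a complete K\"ahler manifold of real dimension $n$ with $\Ric\geq-g$. Then, for every $p\in M$,
\begin{equation}\label{eq:main}
 \int_{B_1(p)}|\Ric|\dd V\leq C(n).
\end{equation}
In particular, if $\Ric\geq0$, then $\mathcal Q_{g,p}(R)\leq C(n)$ for all $p$ and all $R>0$.
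\end{theorem}

The proof also describes where the curvature goes. A pointed Gromov--Hausdorff limit is called \emph{collapsed} if the volumes of the unit balls about the basepoints tend to zero.

\begin{theorem}\label{thm:limit}
Let $X$ be a collapsed limit of complete K\"ahler manifolds $M_i$ of real dimension $n\geq4$ with $\Ric\geq-g$. Let $\mathcal S$ be the set of points of $X$ at which $\R^{n-1}$ is not a tangent cone. Then
\[
 \HH^{n-2}(\mathcal S\cap B_1(x))\leq C(n)\qquad(x\in X),
\]
and every weak limit of the measures $|\Ric_{M_i}|\dd V$ is at most $C(n)\HH^{n-2}|_{\mathcal S}$.
\end{theorem}

The measures $\mathrm dV$ are not renormalized here. The constants come from compactness arguments and are not explicit.

\subsection*{The geometric mechanism}
The three-spheres in~\cite{Cheng} have large total scalar curvature because they contain a very long core circle, although their diameter is bounded. Such a core looks like the axis of $\R^{n-2}\times(\text{thin cone})$ over many scales, while lengths parallel to it drift slowly from one scale to the next. A harmonic splitting map $u$ to $\R^{n-2}$ detects the drift: its Bochner measure concentrates on the core, and $\mathrm du$ degenerates there.

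For a K\"ahler metric with a circle symmetry, the Duistermaat--Heckman formula forbids this drift. The class of the reduced form is affine in the moment map, and the moment map is roughly the squared distance to the core. Our main step is a substitute for this fact which needs no symmetry and no control of the topology near the core. It uses the closedness of $\mathrm{dd}^ch$, where $h$ is a smoothing of the logarithm of the volume of $r$-balls. This function is defined by the metric alone, so it is almost invariant under almost parallel fields, with a linear error. We deduce that $\mathrm du$ degenerates only on a set which is small for a gauge slightly larger than $r^{n-2}$.

Off that set the curvature has bounded integral. If \eqref{eq:main} failed, the normalized curvature would therefore converge to a measure of dimension at least $n-2$ that avoids the almost split balls. We exclude such measures on every $\RCD$ space.

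\subsection*{Related results}
Petrunin~\cite{Pet} proved \eqref{eq:main} under a lower sectional curvature bound, and our final normalization and blow-up follow his. Naber~\cite[Conjecture~3.5]{Naber} proposed the same bound under a lower Ricci bound, and Xu~\cite{Xu} disproved this. Liu--Sz\'ekelyhidi~\cite{LS} treated noncollapsed polarized K\"ahler manifolds. The top degree case of Yang's question under positive bisectional curvature is due to Datar--Pingali--Seshadri~\cite{DPS}.

We use the theorem of Jiang--Liu on noncollapsed balls. Lemma~\ref{lem:linear} is a variant of their linear estimate, and the idea of proving it with a section of the canonical bundle is theirs. Summing such estimates against the drop of the volume ratio is the method of Jiang--Naber~\cite{JN}. Cheeger--Jiang--Naber~\cite{CJN} prove nondegeneration of splitting maps and bounds for singular strata in the noncollapsed case. Their errors are controlled by the total entropy drop, which is unbounded under collapse. Section~\ref{sec:core} replaces that control.

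Section~\ref{sec:split} proves a packing lemma for cores. Section~\ref{sec:flat} bounds the curvature where $u$ does not degenerate, and Section~\ref{sec:core} estimates the set where it does. Section~\ref{sec:rcd} contains the dimension reduction. Section~\ref{sec:proof} proves the two theorems.

\section{Splitting maps on collapsed balls}\label{sec:split}

\subsection{Conventions and known results}
The case $n=2$ of Theorem~\ref{thm:main} follows from the case $n=4$ by taking a product with $\mathbb C$. So let $M$ be complete and K\"ahler, with $n=2m\geq4$, K\"ahler form $\omega$, and $\Ric\geq-\kappa g$, where $0<\kappa\leq1$. Put
\[
 \widehat\Ric=\Ric+\kappa g,\qquad \mu=(\Scal+n\kappa)\dd V,\qquad r_k=2^{1-k}\quad(k\geq1).
\]
Let $v(x,r)$ be the ratio of $\Vol B_r(x)$ to the volume of an $r$-ball in the model space with $\Ric=-\kappa g$. It is nonincreasing in $r$, tends to $1$ as $r\to0$, and takes comparable values on comparable balls. We write $A\lesssim B$ for $A\leq C(n)B$, and $\Psi(\eps)$ for a quantity that tends to zero with $\eps$ when $n$ is fixed.

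We use freely the Poincar\'e, Sobolev, segment and Harnack inequalities, the gradient and heat kernel estimates, and the cutoff functions of~\cite{CC96}. Limit spaces carry renormalized measures and are $\RCD$ spaces. Rellich's theorem holds along convergent sequences, and uniformly convergent functions with bounded Laplacians have strongly convergent gradients~\cite{AH}. We also need the following results.

\smallskip
\noindent(K1) \cite[Theorem~1.1]{JL} If $\kappa r^2\leq1$ and $v(x,r)\geq\eps$, then $\mu(B_r(x))\leq C(n,\eps)r^{n-2}$.

\smallskip
\noindent(K2) \cite[Theorem~1.4]{LS}, with almost volume rigidity~\cite{CC97}. If $\eps$ is small, $\kappa\leq\eps$ and $v(x,1)\geq1-\eps$, then each $B_r(x)$ with $r\leq\eps$ has a holomorphic chart which is a $\Psi(\eps)r$-Gromov--Hausdorff approximation onto its image.

\smallskip
\noindent(K3) \cite{CC96,CC97,Gigli,KL} Let $\kappa_i\to0$. Let $F_i$ be maps to $\R^l$, defined on balls whose radii tend to infinity. Suppose that their Laplacians are constants tending to zero, and that their Gram matrices tend to $I$ in mean on balls of every fixed radius. Then the limit is $\R^l\times Y$, with $Y$ an $\RCD(0,n-l)$ space, and $F_i$ converges to the projection up to a constant. Conversely, harmonic maps of this kind exist if the limit splits $\R^l$. For $l=n-1$, the factor $Y$ is a point in the collapsed case, and a circle or a line otherwise. For $l=n-2$, in the collapsed case, $Y$ is a point, a circle, or a closed subinterval of $\R$ with concave density.

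\smallskip
The heat kernel gradient bound, applied after a cutoff, gives
\begin{equation}\label{eq:potential}
 |\nabla f|(y)\lesssim\fint_{B_1(x)}|f|+\sum_jr_j\fint_{B_{r_j}(y)}1_{B_1(x)}|\Delta f|\qquad(y\in B_{3/4}(x)).
\end{equation}
Put $q=2n/(2n-1)$. For $w\geq0$ and $j\geq k$, interpolation between $L^1$ and $L^\infty$ shows that $y\mapsto r_j\fint_{B_{r_j}(y)}w$ has $L^q$ mean $\lesssim(r_jr_k)^{1/2}\fint_{B_{2r_k}(x)}w$ on $B_{r_k}(x)$.

A harmonic map $u:B_{10}(p)\to\R^{n-2}$ is \emph{$\delta$-splitting} if $\kappa\leq\delta$ and its Gram matrix $\Gamma_{ab}=\langle\nabla u_a,\nabla u_b\rangle$ satisfies $\fint_{B_{10}(p)}|\Gamma-I|\leq\delta$. Set
\[
 \nu=\delta+\sum_a\bigl(|\nabla^2u_a|^2+\widehat\Ric(\nabla u_a,\nabla u_a)\bigr),\qquad D(x,r)=r^2\fint_{B_r(x)}\nu .
\]
On $B_8(p)$, Bochner's formula gives $|\nabla u|\lesssim1$, $|\Delta\Gamma|\lesssim\nu$ and $\fint\nu\lesssim\delta$. For $x\in B_3(p)$ and $k\geq2$, \eqref{eq:potential} and the Poincar\'e inequality now yield
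\begin{equation}\label{eq:osc}
 \Bigl(\fint_{B_{r_k}(x)}|r_k\nabla\Gamma|^q\Bigr)^{1/q}\lesssim\sum_{j<k}2^{j-k}D(x,r_j),\qquad
 \fint_{B_{r_k}(x)}|\Gamma-I|\lesssim\sum_{j<k}D(x,r_j).
\end{equation}

\subsection{Terminal points}
Let $\eta=\eta(n)$ be a small constant, which is fixed at the end of Section~\ref{sec:flat}. A pair $(x,r)$ with $x\in B_3(p)$ and $r\leq\eta$ is \emph{admissible} if $v(x,r)\leq\eta$ and $\fint_{B_s(x)}|\Gamma-I|\leq\eta$ for $r\leq s\leq1$. By (K3), the space $(M,r^{-1}d,x)$ with the map $(u-u(x))/r$ is then $\Psi(\eta)$-close to a model $(\R^{n-2}\times Y,(0,y))$ with its projection, where $\dim Y\leq1$. Choose one model for each admissible pair.

Let $\ell(x,r)\in[0,\infty]$ be the largest $\ell$ for which $B_\ell(y)\subset Y$ is isometric to $(-\ell,\ell)$. We call $x$ \emph{terminal at scale $r$} if $(x,r)$ is admissible and $\ell(x,r)<1$. Both $\ell$ and the diameter of $Y$ are continuous under pointed convergence of models. Hence, given $L$, for sufficiently small $\eta$ we have
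\begin{equation}\label{eq:scale}
 \ell(x,r)\leq L\quad\Longrightarrow\quad\ell(x,s)\leq\frac rs\,\ell(x,r)+\frac1{100}\quad(r\leq s\leq\eta),
\end{equation}
and likewise for the diameter. Indeed, compactness gives this for $s\leq4r$ with a smaller error, and under iteration the errors form a geometric series.

One model has a special role. Let $\mathbf H$ be $\R^{n-2}\times[0,\infty)$ with the measure $t\dd z\dd t$, and call $\{t=0\}$ its \emph{spine}. Suppose that the balls about a point of some model have measure $cr^n$ for all $r$. Then the balls about $y$ have measure $c'r^2$. By concavity of the density, the model is $\mathbf H$ and the point lies on the spine.

\begin{lemma}\label{lem:pack}
Let $\mathcal B$ be a finite family of balls $B=B_r(x)$, with $x$ terminal at scale $r$, and with weights $c(B)\geq0$. Suppose that every $B_{r'}(x')\in\mathcal B$ satisfies
\[
 \sum\{c(B_r(x)):r\geq r',\ d(x,x')<10r\}\leq1 .
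\]
If the centers lie in a ball of radius $R$ and the radii are at most $R$, then $\sum c(B)r^{n-2}\lesssim R^{n-2}$.
\end{lemma}
\begin{proof}
After dividing $\mathcal B$ into boundedly many families, we may assume that the centers are within $\eta$ of each other. Fix $z\in\R^{n-2}$ and consider the balls with $|u(x)-z|<r$. Select a smallest one, with center $x_1$, and discard all those with $d(x,x_1)<10r$. Repeat with the remaining balls. Each step discards weight at most one. It suffices to bound the number of steps, since integration in $z$ then gives the lemma.

Let two selected centers $x,x'$ have distance $d$. Their radii are at most $d/10$, so $|u(x)-u(x')|\leq d/5$. In the model at $(x,d)$, their projections to $Y$ have distance between $0.9$ and $1.01$, and both have $\ell\leq0.12$ by \eqref{eq:scale}. Thus $Y$ is an interval of length between $0.9$ and $1.3$. Now let $x$ belong to a closest pair of selected centers, at distance $d_0$. The diameter version of \eqref{eq:scale} gives $0.9\leq1.3d_0/d+0.01$ for every other selected $x'$. The selected centers are therefore $d_0$-separated points of $B_{2d_0}(x)$, and their number is bounded.
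\end{proof}

In particular, an $R$-ball contains $\lesssim(R/r)^{n-2}$ points which are $r$-separated and terminal at scale $r\leq R$.

\section{Curvature where the splitting persists}\label{sec:flat}

For a map $F$ to $\R^{n-1}$ with $\Delta F_a=n\lambda_a$, where the $\lambda_a$ are constants, put
\[
 \nu_F=\kappa+\sum_a\bigl(|\nabla^2F_a-\lambda_ag|^2+\widehat\Ric(\nabla F_a,\nabla F_a)\bigr).
\]
We call $F$ an \emph{$\eps$-frame} on $B_r(x)$ if $r|\lambda|$, $r^2\fint\nu_F$ and $\fint|\operatorname{Gram}(F)-I|$ are at most $\eps$ there. Its gradient is then bounded on $B_{9r/10}(x)$.

\subsection{Almost Euclidean balls}
\begin{lemma}\label{lem:linear}
There is $\eps_0(n)>0$ such that, if $F$ is an $\eps_0$-frame on $B_r(x)$ and $v(\cdot,r)\geq1-\eps_0$ on this ball, then $\mu(B_{r/2}(x))\lesssim\int_{B_r(x)}\nu_F$.
\end{lemma}
\begin{proof}
\emph{An estimate in a chart.} Write $\Psi=\Psi(\eps_0)$. Suppose first that $F$ is a $\Psi$-frame on a ball $B_2$ which has a chart $z$ as in (K2). With $N=\int_{B_2}\nu_F$, we claim that
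\begin{equation}\label{eq:chart}
 \mu(B_{1/4})\leq CN+\Psi\mu(B_1).
\end{equation}
Write $\mathrm dz_1\wedge\dots\wedge\mathrm dz_m=e^\psi\mathbf e$ with $|\mathbf e|=1$, and $\nabla\mathbf e=i\alpha\otimes\mathbf e$. Then $2\Delta\psi=\Scal$, $|\alpha|=|\nabla\psi|$, and $\pm\mathrm d\alpha$ is the Ricci form. The chart is harmonic and almost isometric, so $\psi$ is bounded above and close to a constant in measure. By the weak Harnack inequality it is $\Psi$-close to a constant in $L^1(B_{3/2})$. Hence $\mu(B_1)\leq\Psi$, and \eqref{eq:potential} gives
\[
 |\alpha|\leq\Psi+w\ \text{ on }B_{3/4},\qquad\|w\|_{L^q(B_{3/4})}\lesssim\mu(B_1).
\]

The $(1,0)$-parts of $n-1$ orthonormal covectors span $\Lambda^{1,0}$. Thus a bounded multiple $s$ of some $\partial F_{a_1}\wedge\dots\wedge\partial F_{a_m}$ has $\fint_{B_{3/4}}|s|=1$. Since $\widehat\Ric$ is Hermitian and nonnegative,
\[
 |\Ric|\,|s|^2\lesssim\nu_F,\qquad|\nabla s|\lesssim\Psi+\nu_F^{1/2}.
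\]
Write $s=\varphi\mathbf e$, so that $|\nabla\varphi|\lesssim\Psi+\nu_F^{1/2}+w$. The mean $\varphi_0$ of $\varphi$ on $B_{3/4}$ has modulus within $\Psi$ of $1$. Let $Z=\{y\in B_{1/2}:|\varphi-\varphi_0|>1/4\}$. The Poincar\'e inequality bounds $|\varphi-\varphi_0|$ by the maximal function of $|\nabla\varphi|$. Therefore $\Vol Z\lesssim N+\mu(B_1)\leq\Psi$.

Choose a smooth $\chi$ which vanishes near zero and equals one on $[1/2,\infty)$. Define $\beta=\chi(|\xi|)\dd\arg\xi$ on $\mathbb C$, and
\[
 \gamma=\varphi^*\beta+\chi(|\varphi|)\alpha=\chi(|s|)|s|^{-2}\operatorname{Im}\langle\nabla s,s\rangle.
\]
On $B_{1/2}$ we have $|\mathrm d\gamma|\lesssim|s|^2|\Ric|+|\nabla s|^21_Z\lesssim\nu_F+\Psi1_Z$. Let $\theta$ be a smooth function on $\mathbb C$ with bounded gradient and $\mathrm d\theta=\beta$ on $\{|\xi-\varphi_0|\leq1/4\}$. Then
\[
 \alpha-\gamma+\mathrm d(\theta\circ\varphi)=(1-\chi)\alpha-\varphi^*(\beta-\mathrm d\theta)
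\]
vanishes on $B_{1/2}\setminus Z$. Integrate its differential against $\omega^{m-1}$ times a cutoff function. By Stokes' theorem and H\"older's inequality,
\[
 \mu(B_{1/4})\lesssim N+\int_Z(\Psi+\nu_F^{1/2}+w)
 \lesssim N+\Psi\Vol Z+(N\Vol Z)^{1/2}+\mu(B_1)(\Vol Z)^{1/(2n)}.
\]
This implies \eqref{eq:chart}, where Young's inequality makes the coefficient of $\mu(B_1)$ as small as we wish at the cost of enlarging $C$.

\smallskip\noindent\emph{Absorption.} In the setting of the lemma take $r=1$ and $N=\int_{B_1}\nu_F$. Let $y\in B_{3/4}(x)$ and $t\leq\eps_0/2$. If $N\leq\eps_0t^n$, the Poincar\'e inequality on the dyadic balls about $y$ shows that $F$ is a $\Psi$-frame on $B_{2t}(y)$, and \eqref{eq:chart} applies. Otherwise (K1) gives $\mu(B_t(y))\lesssim\eps_0^{-1}t^{-2}N$. In both cases
\[
 t^2\mu(B_{t/4}(y))\leq C(\eps_0)N+\Psi t^2\mu(B_t(y)).
\]
For small $\eps_0$, the absorption lemma~\cite[Section~2.8]{Simon} removes the last term.
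\end{proof}

\subsection{Collapse in one direction}
\begin{lemma}\label{lem:flat}
There are $\eps_1(n),\eps_2(n)>0$ with the following property. Let $\eps>0$, $\kappa r^2\leq1$, and let $E\subset B_r(x)$ be Borel. Suppose that for all $y\in E$ and $s\leq r$, either $v(y,s)>\eps$ or $(M,s^{-1}d,y)$ is $\eps_1$-close to $\R^{n-1}$. Then
\[
 \mu(E)\leq C(n,\eps)\,r^{n-2}v(x,r)^{1/2}.
\]
If $F$ is an $\eps_2$-frame on $B_{4r}(x)$, the right side may be multiplied by $r^2\fint_{B_{4r}(x)}\nu_F$.
\end{lemma}
\begin{proof}
\emph{A covering.} Take $r=1$, let $F$ be as stated, and put $e=\fint_{B_4(x)}\nu_F$. For a small $\theta(n)$ and $y\in B_1(x)$, define
\begin{align*}
 \rho(y)&=\sup\Bigl\{s\leq1:s^2\fint_{B_s(y)}\nu_F>\theta s^{1/4}\Bigr\},\\
 b(y)&=\sup\{s\leq\theta:v(\cdot,s)\geq1-\eps_0\text{ on }B_s(y)\},
\end{align*}
where $\sup\emptyset=0$. The function $b$ is positive and $1$-Lipschitz. If $\eps_2$ is small, then $\rho\leq\theta$, and the Poincar\'e inequality shows that $F$ is a $C\theta^{1/2}$-frame on $B_s(y)$ for $\rho(y)\leq s\leq1$. For suitable $\theta$ and $c(n)>0$ we have
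\begin{equation}\label{eq:alt}
 v(y,s/2)\geq\sqrt2\,v(y,s)\quad\text{or}\quad b(y)\geq cs\qquad(\rho(y)\leq s\leq\theta).
\end{equation}
Indeed, by (K3), a sequence of counterexamples with $\theta,c\to0$ either collapses to $\R^{n-1}$, so that the ratio tends to $2$, or converges without collapse to a flat manifold.

The set $\{\rho\leq b/10\}$ has a cover by balls $B_{b(y)/20}(y)$, centered in it, whose doubles have bounded overlap. By Lemma~\ref{lem:linear} its $\mu$-measure is $\lesssim e\,v(x,1)$. At the remaining points, \eqref{eq:alt} gives $v(y,\rho(y))\gtrsim\rho(y)^{-1/2}v(x,1)$. Cover those in $E$ by balls $B_{5\rho_i}(y_i)$, where $y_i\in E$, $\rho_i=\rho(y_i)$, and the balls $B_{\rho_i}(y_i)$ are disjoint. The definition of $\rho$ gives $\sum\rho_i^{n-7/4}v(y_i,\rho_i)\lesssim e\,v(x,1)$. Hence
\[
 \sum\rho_i^{n-2}v(y_i,\rho_i)^{1/2}\lesssim e\,v(x,1)^{1/2}.
\]

\noindent\emph{Iteration.} Let $K$ be the supremum of $\mu(E\cap B_s(y))/(s^{n-2}v(y,s)^{1/2})$ over $y\in E$ and $s\leq\eps_1r$. It is finite because $M$ is smooth. If $v(y,s)>\eps$, the quotient is bounded by (K1). Otherwise $B_{4s}(y)$ has a harmonic $\Psi(\eps_1)$-frame, and the covering bounds the quotient by $C+\Psi(\eps_1)K$. Thus $K\leq C(n,\eps)$ for small $\eps_1$, which gives the first assertion. Applying it to the balls of the covering for $F$ gives the second.
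\end{proof}

\subsection{Summation along the core}
Let $u$ be $\delta$-splitting and $0<\eps\leq\eta$. Write $k(y)$ for the first $k$ with $v(y,r_k)>\eps$.

\begin{proposition}\label{prop:good}
The set $E=\{y\in B_1(p):\sum_{j\leq k(y)}D(y,r_j)\leq\eta^2\}$ satisfies $\mu(E)\leq C(n,\eps)$.
\end{proposition}
\begin{proof}
By \eqref{eq:osc}, the pair $(y,s)$ is admissible when $y\in E$, $s\leq\eta$ and $v(y,s)\leq\eps$. Let $j(y)$ be the last $j<k(y)$ for which $y$ is terminal at scale $r_j$. By \eqref{eq:scale}, the hypothesis of Lemma~\ref{lem:flat} holds at $y$ for $s\leq c(n)r_{j(y)}$. If there is no such $j$, it holds for $s\leq c(n)\eta$, so the set of these points has bounded measure.

Consider next the points with $j(y)=k(y)-1$. Choose a disjoint subfamily of the balls $B_{10r_{j(y)}}(y)$ whose fivefold enlargements cover them. Lemma~\ref{lem:pack}, with all weights one, gives $\sum r_{j(y)}^{n-2}\lesssim1$. Thus (K1) bounds their measure.

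It remains to treat the sets $E_j=\{y\in E:j(y)=j\leq k(y)-2\}$. Take a maximal $r_j$-separated subset of each $E_j$. Give each resulting ball $B=B_{r_j}(y)$ the weight $c(B)=r_j^{2-n}\mu(E_j\cap B)$. For a large power of two $L=L(n)\leq1/\eta$, we claim that every $x\in B_{10r_j}(y)$ satisfies
\begin{equation}\label{eq:annulus}
 c(B)\leq C(n,\eps)\,v(x,Lr_j)^{1/2}e,\qquad e=1-\frac{v(x,Lr_j)}{v(x,r_j/L)}+D(x,Lr_j).
\end{equation}
If $x\in E_l$, the right side has bounded sum over $j\leq l$, because $(1-b/a)\sqrt b\leq2(\sqrt a-\sqrt b)$ for $b\leq a$. Lemma~\ref{lem:pack} then finishes the proof.

If $e\geq1/L$, the first part of Lemma~\ref{lem:flat} gives \eqref{eq:annulus}. Otherwise rescale so that $r_j=1$, and note that $\kappa\leq e$. Solve $\Delta f=n$ on $B_{100}(x)$ with boundary values $d_x^2/2$. Laplacian comparison and integration against a radial cutoff show that the measure $n-\Delta(d_x^2/2)$ has total variation $\lesssim e\Vol B_1(x)$ on this ball. Hence $f-d_x^2/2$ and its gradient have $L^1$ mean $\lesssim e$. Since $|\nabla f|\lesssim1$ on $B_{50}(x)$, the function $|\nabla f|^2-2f$ also has $L^1$ mean $\lesssim e$ there. Integrating
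\[
 \tfrac12\Delta(|\nabla f|^2-2f)=|\nabla^2f-g|^2+\Ric(\nabla f,\nabla f)
\]
against a cutoff gives $\fint_{B_{20}(x)}\nu_{(u,f)}\lesssim e$.

If $L$ is large and then $\eta$ is small, the space is close to $\mathbf H$ with $x$ on the spine, and $f$ and its gradient are close to those of $(|z|^2+t^2)/2$. A point of $E_j\cap B$ is not terminal at scale $1/2$, so it has $t\geq1/3$. On a ball of fixed small radius about it, a bounded linear transform of $(u,f)$ is therefore an $\eps_2$-frame. The second part of Lemma~\ref{lem:flat} gives \eqref{eq:annulus}.
\end{proof}

\section{Nondegeneration along the core}\label{sec:core}

Let $u$ be $\delta$-splitting. We will choose $\eps=\eps(n)$ much smaller than $\eta$, and then take $\delta$ much smaller than $\eps$. Put $\hat v=v/v(p,1)$, so that $\hat v\gtrsim1$ at all points and scales considered, and put $a=1/(4n)$. Let $G_k$ be the set of $y\in B_1(p)$ with $v(y,r_k)\leq\eps$ and
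\begin{equation}\label{eq:stop}
 D(y,r_j)\leq\delta^{1/2}j^{-1/5}\hat v(y,r_j)^{-a}\quad(j\leq k),\qquad
 \sum_{j\leq k}j^{1/20}D(y,r_j)\leq\delta^{1/8}.
\end{equation}
These sets decrease and are eventually empty. Let $N_k$ be the open $2r_k$-neighborhood of $G_k$.

\begin{proposition}\label{prop:energy}
There is $\eps(n)>0$ such that, for all sufficiently small $\delta$,
\[
 \EE:=\sum_kk^{1/10}\int_{N_k}\frac{\nu}{v(\cdot,r_k)}\dd V\lesssim\delta^{1/4}.
\]
\end{proposition}

Call $x$ \emph{$k$-conical} if $v(x,\eps r_k)\leq(1+\eps)v(x,r_k/\eps)$. Monotonicity of $v$ gives, for $b>0$,
\begin{equation}\label{eq:noncone}
 \sum\{v(x,r_k)^{-b}:k\geq j,\ x\text{ is not $k$-conical}\}\leq C(\eps,b)\,v(x,r_j)^{-b}.
\end{equation}
The difficulty therefore lies in the set $C_k$ of $k$-conical points of $N_k$. Let $k_0$ be the first index with $r_{k_0}\leq\delta$. For $k\geq k_0$ and $x\in C_k$, put $d_k(x)=\sum_{j<k}2^{(j-k)/2}D(x,r_j)$. Then \eqref{eq:stop} and $D(x,1)\geq\delta$ imply
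\begin{equation}\label{eq:dk}
 r_k^{3/2}\leq\delta r_k^{1/2}\leq d_k(x)\lesssim\delta^{1/2}k^{-1/5}\hat v(x,r_k)^{-a}.
\end{equation}
Until Subsection~\ref{sec:sum}, fix $k\geq k_0$ and rescale the metric and $u$ so that $r_k=1$. By \eqref{eq:osc}, the space near each point of $C_k$ is $\Psi(\eps)$-close to $\mathbf H$. All nearby conical points are close to the spine, and so they are terminal.

\subsection{Test functions}
For $j=1,2$, define functions on all of $M$ by
\[
 U_j(y)=\log\int(1-d(y,\cdot)/j)_+\dd V,\qquad h_j=(1-\Delta)^{-1}U_j,\qquad h=h_1.
\]
Volume doubling and the heat flow gradient estimate bound $|\nabla U_j|$, $|\nabla h_j|$ and $|\Delta h_j|=|h_j-U_j|$ by $C(n)$. In particular, $e^{h(y)}$ is comparable to $\Vol B_1(y)$.

A bar denotes the corresponding function of $t$ on $\mathbf H$. We have $e^{\bar U_1(t)}=\int(t+s)_+\varpi(s)\dd s$ for an even function $\varpi\geq0$ supported in $[-1,1]$. Hence
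\[
 t\bar U_1'(t)=1-e^{-\bar U_1(t)}\int_t^\infty s\varpi(s)\dd s
\]
is nondecreasing from $0$ to $1$. Since $\bar U_2(t)-\bar U_1(t/2)$ is constant, $\bar U_2-\bar U_1$ is nonincreasing and nonconstant. The Laplacian on functions of $t$ is $\partial_t^2+t^{-1}\partial_t$. The maximum principle shows that $\bar h'>0$ for $t>0$, and that $\bar b=\bar h_2-\bar h_1$ has $\bar b'<0$ for $t>0$ and $\bar b''(0)<0$.

Fix a nonzero smooth $\phi\geq0$ with support in $\bar b((1,2))$. On $M$ and on $\mathbf H$, set
\[
 \Phi=e^{-h}\phi(h_2-h_1),\qquad\Theta=2\Phi\Delta h+\langle\nabla\Phi,\nabla h\rangle .
\]
On $\mathbf H$, define
\[
 \bar\Lambda(t)=\int_t^\infty\bar\Theta\bar h'\dd s=-\bar\Phi(\bar h')^2+2\int_t^\infty\bar\Phi(\bar h')^2\frac{\mathrm ds}s .
\]
This function vanishes for $t\geq2$ and is a \emph{positive} constant for $t\leq1$. Since $\bar b''(0)\neq0$, we can write $\bar\Lambda=e^{-\bar h}\lambda(\bar b)$ with $\lambda\in C^1_c(\R)$ vanishing below $\bar b(2)$. On $M$, put $\Lambda=e^{-h}\lambda(h_2-h_1)$. Changing the normalization of the measure multiplies $\Phi,\Theta,\Lambda$ by a common constant. By strong convergence of gradients, the following statements hold on $B_{30}(x)$ for $x\in C_k$.

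\smallskip
\noindent(M1) The bounded field $e^h(\nabla\Lambda+\Theta\nabla h)$ has $L^2$ mean at most $\Psi(\eps)$.

\noindent(M2) We have $\Lambda\gtrsim e^{-h}$ at conical points, and $|\nabla h|\gtrsim1$ on a definite fraction of the ball.

\noindent(M3) The support of $\Phi$ lies near $\{1\leq t\leq2\}$. Every point of $W=\supp\Phi\cup\supp\Lambda$ is within distance $3$ of a terminal point.

\subsection{The K\"ahler identity}
Let $A(y)$ be the inverse of the average of $\Gamma$ with weight $(1-d(y,\cdot))_+$. It is close to $I$ near $C_k$. Put $P=A^{ab}\mathrm du_a\otimes\mathrm du_b$. Since $u$ is harmonic,
\begin{equation}\label{eq:divP}
 \divg P=\tfrac12A^{ab}\nabla\Gamma_{ab}+\langle\nabla A^{ab},\nabla u_a\rangle\nabla u_b.
\end{equation}
Below, $X$ ranges over the fields $\nabla u_a$ and $J\nabla u_a$. They are divergence free and satisfy $|\nabla X|^2\leq\nu$. Define the error terms
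\begin{align*}
 \fd&=|A\Gamma-I|+|P-J^*P|,\\
 \fq&=\fd\,(1+|\nabla^2h|)+\sum_{X,j}\bigl(|Xh_j|+|\nabla_X\nabla h_j|\bigr),\\
 \fe&=1_{\supp\Phi}\,\fq\Bigl(\fq+\sum_X|XU_1|\Bigr)+|\nabla A|(|\nabla\Gamma|+\fq)+e^h|\divg P|\,|\nabla\Lambda+\Theta\nabla h|.
\end{align*}

\begin{lemma}\label{lem:identity}
If $\zeta:M\to[0,1]$ is Lipschitz and supported within distance $21$ of $C_k$, then
\[
 \Bigl|\int\zeta\Lambda A^{ab}\Delta\Gamma_{ab}\Bigr|\lesssim\int\zeta e^{-h}\fe+\int_W|\nabla\zeta|e^{-h}(\fq+|\nabla\Gamma|+|\nabla A|).
\]
\end{lemma}
\begin{proof}
Write $\equiv$ for equality up to a bounded multiple of the right side. Put $S=\nabla^2h$. Because $\mathrm{dd}^ch$ is closed and $J$ is parallel, the tensor
\[
 T=(\Delta h)g-S-J^*S
\]
is divergence free.

At each point there is an orthogonal projection $\Pi$ onto a complex hyperplane with $|P-\Pi|\lesssim\fd$. Indeed, the nonzero eigenvalues of $P$ are those of $A\Gamma$, and $P$ commutes with $J$ up to $\fd$. It follows that $|S\Pi|+|\Pi\nabla h_j|\lesssim\fq$. Put $\tau=\tr(\Pi S)$. On the complex line $\ker\Pi$, the tensor $S+J^*S$ equals $(\Delta h-\tau)g$. Thus $T$ equals $\tau g$ on that line, and its other blocks agree with those of $(\Delta h)\Pi$ up to $O(\fq)$. Consequently
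\begin{gather*}
 \langle T,S\rangle=2\tau\Delta h+O(\fq^2),\qquad|T\nabla h|\lesssim\fq,\\
 T(\nabla\Phi,\nabla h)=\tau\langle\nabla\Phi,\nabla h\rangle+O(e^{-h}\fq^2).
\end{gather*}
The identity $\int\langle T,\nabla(\zeta\Phi\nabla h)\rangle=0$ now gives $\int\zeta\Theta\tau\equiv0$.

We have $P-\Pi=P(P-\Pi)+(P-\Pi)\Pi+(A-A\Gamma A)^{ab}\mathrm du_a\otimes\mathrm du_b$. Therefore $\tau=\langle P,S\rangle+O(\fq^2)$. Also $|X\Theta|\lesssim e^{-h}(\fq+|XU_1|)$, because $\Delta h=h-U_1$. Integration by parts yields
\[
 \int\zeta\Theta\langle\divg P,\nabla h\rangle=-\int\zeta\Theta\langle P,S\rangle-\int P(\nabla(\zeta\Theta),\nabla h)\equiv0.
\]
The last term of $\fe$ allows us to replace $\Theta\nabla h$ by $-\nabla\Lambda$, so $\int\langle\divg P,\nabla(\zeta\Lambda)\rangle\equiv0$. Finally, insert \eqref{eq:divP}. Integrate its first term by parts, and use $|X\Lambda|\lesssim e^{-h}\fq$ for its second term.
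\end{proof}

\subsection{The size of the errors}
\begin{lemma}\label{lem:errors}
Let $x\in C_k$ and $d=d_k(x)$. On $B_{30}(x)$,
\[
 \fint\fe\lesssim d,\qquad\fint(\fq+|\nabla\Gamma|+|\nabla A|)\lesssim d^{1/2}.
\]
If the integral of $\nu$ over the points of $B_{1/\eps}(x)$ that are not $k$-conical is at most $\eps d\Vol B_1(x)$, then $\fint\fe\leq\Psi(\eps)d$.
\end{lemma}
\begin{proof}
\emph{The general bounds.} Norms are taken with the measure $\mathrm dV/\Vol B_1(x)$, on balls about $x$ of fixed radius. Let $R_0=2^{k-1}$ be the original unit of length. Then $\fint_{B_R(x)}\nu\lesssim d$ for $1\leq R\leq R_0$. By \eqref{eq:osc},
\[
 \|\nabla\Gamma\|_q+\|\nabla A\|_\infty+\|\divg P\|_q\lesssim d,\qquad\|A\Gamma-I\|_2^2\lesssim\|A\Gamma-I\|_q^q\lesssim d^q .
\]

Since $\divg X=0$, we may let $X$ act on both variables of $d(y,z)$ when we differentiate $U_j$. The first variation formula then gives
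\[
 |XU_j|(y)\lesssim\fint_{B_2(y)}\Bigl(\int_{\gamma_{yz}}|\nabla X|\Bigr)\dd z,
\]
where $\gamma_{yz}$ is a minimizing geodesic. By the segment inequality,
\begin{equation}\label{eq:invariant}
 \fint_{B_1(y)}|XU_j|^b\lesssim\fint_{B_{10}(y)}|\nabla X|^b\qquad(b=1,2).
\end{equation}
Commuting $X$ with the Laplacian, again using $\divg X=0$, gives
\begin{equation}\label{eq:commute}
 (1-\Delta)(Xh_j)=XU_j-\divg\bigl((\mathcal L_Xg)\nabla h_j\bigr).
\end{equation}
Test this with $\chi^2Xh_j$, where $\chi=(e^{-d_x/4}-e^{-R_0/8})_+$. The truncation contributes an error which is exponentially small in $R_0$, and hence $\lesssim d$ by \eqref{eq:dk}. We obtain
\begin{equation}\label{eq:weighted}
 \int\chi^2\bigl(|Xh_j|^2+|\nabla(Xh_j)|^2\bigr)\lesssim d\Vol B_1(x).
\end{equation}
Note that $|\nabla_X\nabla h_j|\lesssim|\nabla(Xh_j)|+|\nabla X|$.

Put $Q=P-J^*P$. Comparing $\ker P$ with the complex line through $\nabla h$ gives
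\[
 |\nabla h|\,|Q|\lesssim|A\Gamma-I|+\sum|Xh| .
\]
The gradients of $Q$ and $A\Gamma$ are $\lesssim|\nabla^2u|+|\nabla A|$. By (M2) and the Poincar\'e inequality, $\|\fd\|_{W^{1,2}}^2\lesssim d$. Since $\nabla h$ and $\Delta h$ are bounded, Bochner's formula gives
\begin{equation}\label{eq:hardy}
 \int\varphi^2|\nabla^2h|^2\lesssim\int(\varphi^2+|\nabla\varphi|^2)
\end{equation}
for compactly supported $\varphi$. Taking $\varphi$ to be $\fd$ times a cutoff, we get $\|\fq\|_2^2\lesssim d$. Both general bounds follow.

\smallskip\noindent\emph{The improved bound.} Consider a sequence satisfying the extra hypothesis with $\eps\to0$. Then $d\to0$, the spaces converge to $\mathbf H$, and conical points converge to the spine. Thus $\nu/d\to0$ in $L^1$ on compact sets off the spine. Since the spine has measure zero, $d^{-1/2}|\nabla X|\to0$ in $L^1_{\rm loc}$. By \eqref{eq:invariant}, the same is true of $d^{-1/2}XU_j$.

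By \eqref{eq:commute}, \eqref{eq:weighted} and Rellich's theorem, $d^{-1/2}Xh_j$ subconverges in $L^2_{\rm loc}$ to a solution of $(1-\Delta)\varphi=0$ with finite weighted energy. The same energy estimate shows that $\varphi=0$. The $L^1$ Poincar\'e inequality and the $W^{1,2}$ bound now give $d^{-1/2}\fd\to0$ in $L^2_{\rm loc}$. Off the spine, the Caccioppoli inequality for \eqref{eq:commute}, together with \eqref{eq:hardy}, shows that $d^{-1/2}\fq\to0$ in $L^2_{\rm loc}$.

By (M3), the first term of $\fe$ has mean $o(d)$. The second has mean $O(d^{3/2})$. The third has mean $o(d)$ by (M1) and H\"older's inequality.
\end{proof}

\subsection{Summation over scales}\label{sec:sum}
\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We return to the original metric. The terms with $k<k_0$ contribute $\lesssim k_0^2\delta\lesssim\delta^{1/4}$.

For $k\geq k_0$, apply Lemma~\ref{lem:identity} with a cutoff which falls linearly from one to zero between distances $20r_k$ and $21r_k$ from $C_k$. Let $\mathcal X_k$ be a maximal $r_k$-separated subset of $C_k$. By (M3), the set $W\cap\{\nabla\zeta\ne0\}$ is covered by the $4r_k$-balls about an $r_k$-separated set $\mathcal Z_k$ of terminal points, whose distances from $C_k$ lie in $[17r_k,24r_k]$. Let $O_k$ be the set of points within $2r_k/\eps$ of $G_k$ that are not $k$-conical.

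Bochner's formula gives $\nu-C\delta\leq A^{ab}\Delta\Gamma_{ab}\leq C\nu$. After rescaling, the term $C\delta$ is negligible compared with $d_k$, by \eqref{eq:dk}. Using (M2), Lemma~\ref{lem:errors} and \eqref{eq:dk}, we obtain
\begin{equation}\label{eq:three}
\begin{split}
 \int_{N_k}\frac\nu{v(\cdot,r_k)}\leq{}&\Psi(\eps)\sum_{x\in\mathcal X_k}r_k^{n-2}d_k(x)+C(\eps)\int_{O_k}\frac\nu{v(\cdot,r_k)}\\
 &+C\delta^{1/4}k^{-1/10}\sum_{z\in\mathcal Z_k}r_k^{n-2}\hat v(z,r_k)^{-a/2}.
\end{split}
\end{equation}
Multiply by $k^{1/10}$ and sum over $k\geq k_0$.

\smallskip\noindent\emph{The first term.} For $j<k$, the balls $B_{r_j}(x)$ with $x\in\mathcal X_k$ lie in $N_j$. By Lemma~\ref{lem:pack}, their overlap is $\lesssim(r_j/r_k)^{n-2}$. Hence $\sum_xr_k^{n-2}D(x,r_j)\lesssim\int_{N_j}\nu/v(\cdot,r_j)$, and the total contribution is at most $\Psi(\eps)\EE$.

\smallskip\noindent\emph{The second term.} For small $\delta$ we have $O_k\subset N_j$ whenever $j\leq k/2$. Also $k^{1/10}\lesssim k_0^{-1}\sum_{j\leq k/2}j^{1/10}$. Summing first over $k$ by \eqref{eq:noncone}, we get at most $C(\eps)\EE/k_0$.

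\smallskip\noindent\emph{The third term.} Suppose that $z'$ is within $10r_k$ of $\mathcal Z_k$. Then $z'\notin C_k$. So either $z'$ is not $k$-conical, or $2r_k\leq d(z',G_k)\leq36r_k$. Since $d(z',G_k)$ is nondecreasing in $k$, the latter holds for at most five values of $k$. By \eqref{eq:noncone}, Lemma~\ref{lem:pack} applies with the weights $\hat v(z,r_k)^{-a/2}/C(\eps)$. The total is at most $C(\eps)\delta^{1/4}$.

The sum $\EE$ is finite. Choose $\eps$ with $\Psi(\eps)\leq1/4$, and then $\delta$ so small that $C(\eps)/k_0\leq1/4$. The first two contributions can then be absorbed.
\end{proof}

\subsection{The covering estimate}
Define the gauge $\fh(\rho)=\rho^{n-2}(1+|\log\rho|)^{1/20}$.

\begin{proposition}\label{prop:cover}
If $\delta\leq\delta(n)$, there are finitely many balls $B_i$, of radii $\rho_i$, such that
\[
 \sum\fh(\rho_i)\lesssim\delta^{1/8},\qquad\mu\Bigl(B_1(p)\setminus\bigcup B_i\Bigr)\lesssim1.
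\]
Moreover, each $y\in B_1(p)\setminus G_k$ with $v(y,r_k)\leq\eps$ lies in a ball $B_i$ with $\rho_i\geq r_k$.
\end{proposition}
\begin{proof}
For $y\in B_1(p)$, let $k$ be the first index with $y\notin G_k$. If $v(y,r_k)>\eps$, then $y$ belongs to the set $E$ of Proposition~\ref{prop:good}. Otherwise $k\geq2$, and one of the two conditions in \eqref{eq:stop} fails.

Consider the points where the first condition fails. Selecting larger balls first, choose disjoint balls $B_{r_{k_i}}(y_i)$ whose triples cover these points. Put $\hat v_i=\hat v(y_i,r_{k_i})$, and let $m_i$ be the integral of $\nu/v(p,1)$ over the $i$th ball. Then $\sum m_i\lesssim\delta$. The $i$th ball lies in $N_j$ for all $j<k_i$, so $\sum m_ik_i/\hat v_i\lesssim\EE$. The failed condition and H\"older's inequality give
\[
 \sum\fh(r_{k_i})\lesssim\delta^{-1/2}\sum k_i^{1/4}\hat v_i^{\,a-1}m_i\lesssim\delta^{-1/2}\sum(k_i/\hat v_i)^{1/4}m_i\lesssim\delta^{1/4}\EE^{1/4}.
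\]

At each remaining point, $\sum_{j<k}j^{1/20}D(y,r_j)\geq\delta^{1/8}/2$. Take a maximal $r_j$-separated subset of each $G_j$, and give each resulting ball $B=B_{r_j}(x)$ the weight $c(B)=C\delta^{-1/8}j^{1/20}D(x,2r_j)$. Then $\sum c(B)\fh(r_j)\lesssim\delta^{-1/8}\EE$. For suitable $C$, the balls with $j<k$ that contain $y$ have total weight at least one.

We remove the weights as in~\cite[2.10.24]{Fed}. Take $\lceil Nc(B)\rceil$ copies of each ball. Select a maximal disjoint subfamily, larger balls first, remove it, and do this $N$ times. Each round removes at most one ball containing $y$. So in every round, $y$ lies in the triple of a selected ball of radius at least $r_k$. For large $N$, the round with the smallest sum of gauges gives the required cover.
\end{proof}

\section{Dimension reduction in collapsed spaces}\label{sec:rcd}

This section uses no complex structure. Tangent cones of collapsed spaces need not be metric cones, so the usual cone splitting argument is not enough. We supplement it with the refined Kato inequality: if $f$ is harmonic on an open subset of an $\RCD(0,N)$ space, then $|\nabla f|^\beta$ is subharmonic for $\beta=(N-2)/(N-1)$. This follows from Gigli--Violo~\cite{GV} by letting the exponent decrease to $\beta$. Its use for Green functions goes back to Colding--Minicozzi~\cite{CM}.

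\subsection{Splitting one line}
\begin{lemma}\label{lem:line}
Let $(Y,\mm)$ be an $\RCD(0,N)$ space with $N\geq3$. Let $Y_\infty$ be the set of $y$ with $r^{-N}\mm(B_r(y))\to\infty$ as $r\to0$. At $\HH^{N-2}$-almost every point of $Y_\infty$, every tangent cone contains a line.
\end{lemma}
\begin{proof}
We may assume that $Y$ is not a point. Call $y$ \emph{bad} if some tangent cone at $y$ contains no line.

\smallskip\noindent\emph{A loss at bad points.} If $y$ is bad, there is an integer $L>3$ such that the following holds for arbitrarily small $r$:
\begin{equation}\label{eq:loss}
\begin{gathered}
 \text{if $f,H$ are harmonic on $B_{Lr}(y)$ and $|\nabla f|^\beta\leq H$,}\\
 \text{then $|\nabla f|^\beta\leq(1-1/L)H(y)$ on $B_{3r}(y)$.}
\end{gathered}
\end{equation}
Otherwise take counterexamples with $L\to\infty$ and $H(y)=1$, along radii defining that tangent cone. By the gradient estimate, $H\to1$ uniformly on bounded sets after rescaling. The weak Harnack inequality for the superharmonic function $H-|\nabla f|^\beta$ then gives $|\nabla f|\to1$ in $L^1_{\rm loc}$. The limit of $f$ is harmonic with unit gradient, so the tangent cone splits a line. This is a contradiction.

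\smallskip\noindent\emph{Points of linear growth.} Only countably many bad points satisfy $\liminf_{\rho\to0}\mm(B_\rho(y))/\rho>0$. To see this, fix $z\in Y$ and let $y\neq z$ be such a point. By the measure contraction property, the contractions of $B_\rho(y)$ toward $z$ with ratios in $[1/2,1]$ have measure at least $c\rho$, and at least $c/\rho$ of them are disjoint. Letting $\rho\to0$, we find that the union of the geodesics from $z$ to $y$ has positive measure. A bad point is interior to no geodesic, and geodesics do not branch~\cite{Deng}. So these unions meet only at $z$ for different $y$.

\smallskip\noindent\emph{Green functions.} Now let $\liminf\mm(B_\rho(y_0))/\rho=0$, and fix $R$ with $B_{3R}(y_0)\neq Y$. Let $g_y$ be the Dirichlet Green function of $B_{2R}(y_0)$ with pole $y\in B_\rho(y_0)$, where $\rho<R/10$. Put $w_y=|\nabla g_y|^\beta$. We use the gradient estimate and the standard bound
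\[
 g_y(z)\leq C\int_{d(y,z)}^{2R}\frac{s\dd s}{\mm(B_s(y))}\qquad(d(y,z)\leq3R/2).
\]
They give $w_y\leq C_0$ on $B_R(y_0)\setminus B_{R/2}(y_0)$, with $C_0$ independent of $\rho$. For $y\in Y_\infty$ they also give $w_y(z)=o(d(y,z)^{2-N})$ as $z\to y$.

Testing $\Delta g_y=-\delta_y$ with a radial cutoff shows that the integral of $|\nabla g_y|$ over $B_{4\rho}(y_0)\setminus B_{3\rho}(y_0)$ is at least $\rho$. By the mean value inequality, the average of $w_y$ over $B_{5\rho}(y_0)\setminus B_{2\rho}(y_0)$ is at least $c(N)(\rho/\mm(B_\rho(y_0)))^\beta$. Fix $\rho$ for which this number exceeds $C_0$.

\smallskip\noindent\emph{The maximum principle.} Fix $L$, and let $Z$ be the set of points of $Y_\infty\cap B_\rho(y_0)$ satisfying \eqref{eq:loss} for arbitrarily small $r$. Let $K>0$. For each $y\in Z$, choose such an $r<\rho/(2L)$ with $Kr^{N-2}w_y\leq1$ on $B_{3r}(y)\setminus B_r(y)$. Take finitely many of these pairs $(y_i,s_i)$ with disjoint balls $B_{2Ls_i}(y_i)$. The function
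\[
 w=K\sum_is_i^{N-2}w_{y_i}
\]
is bounded and subharmonic on $B_R(y_0)\setminus\bigcup\overline B_{s_i}(y_i)$. Its essential supremum $w^*$ exceeds $C_0K\sum s_i^{N-2}$, which bounds $w$ near the outer boundary. Thus $w^*$ equals the essential supremum over one annulus $B_{3s_i}(y_i)\setminus B_{s_i}(y_i)$.

On that annulus the $i$th term is at most one. Apply \eqref{eq:loss} to each other term and its harmonic replacement on $B_{Ls_i}(y_i)$. These replacements have sum at most $w^*$. Hence $w^*\leq1+(1-1/L)w^*$, and $\sum s_i^{N-2}\leq L/(C_0K)$. Since $K$ is arbitrary, Vitali's lemma gives $\HH^{N-2}(Z)=0$. Countably many choices of $y_0$ and $L$ cover all remaining bad points of $Y_\infty$.
\end{proof}

\subsection{Exceptional measures}
Let $X$ be an $\RCD(-\kappa,n)$ space. A ball $B_r(x)$ is \emph{$\delta$-split} if $\kappa r^2<\delta$ and $(X,r^{-1}d,x)$ has pointed Gromov--Hausdorff distance less than $\delta$ from a product $\R^{n-2}\times Y$. A measure $\sigma$ with bounded support is \emph{exceptional} if it has the following two properties, for some function $\Psi$ tending to zero at zero.

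\smallskip
\noindent(E1) Every ball satisfies $\sigma(B_r(x))\leq r^{n-2}$.

\noindent(E2) For small $\delta$, every $\delta$-split ball $B_r(x)$ is covered, up to a $\sigma$-null set, by countably many closed balls whose radii satisfy $\sum\fh(\rho_j/r)\leq\Psi(\delta)$.

\begin{lemma}\label{lem:closed}
Let $X_i\to X$, and let $\sigma_i\to\sigma$ weakly, with uniformly bounded supports. Suppose that each $\sigma_i$ satisfies (E1), and satisfies (E2) with a common $\Psi$ up to a set of measure $\epsilon_ir^{n-2}$, where $\epsilon_i\to0$. Then $\sigma$ is exceptional.
\end{lemma}
\begin{proof}
Property (E1) passes to the limit. A $\delta$-split ball $B_r(x)$ is a limit of $\delta$-split balls. Order their covering balls by decreasing radius, and pass to a subsequence along which each converges. The limit balls satisfy the same gauge bound. For $s<1$, the number of covering balls of radius at least $sr$ is bounded. By (E1), the others have total $\sigma_i$-measure $\lesssim|\log s|^{-1/20}r^{n-2}$. This therefore bounds the $\sigma$-measure of any compact subset of $B_r(x)$ that misses the limit balls. Let $s\to0$.
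\end{proof}

\begin{proposition}\label{prop:zero}
Every exceptional measure is zero.
\end{proposition}
\begin{proof}
Suppose that $\sigma\neq0$. Apply (E2) to a countable dense family of balls, with rational $\delta$. We obtain a Borel set $Z_0$ of full measure on which the coverings hold without a null set. After changing $\Psi$, this is true for all $\delta$-split balls. By (E1), $\HH^{n-2}(Z_0)>0$. By~\cite{How}, there is a compact $Z\subset Z_0$ with $0<\HH^{n-2}(Z)<\infty$.

The upper density of $\HH^{n-2}|_Z$ is positive and bounded almost everywhere~\cite[2.10.19]{Fed}. After shrinking $Z$, a multiple of this measure is therefore exceptional. At almost every $x\in Z$, blow up along radii realizing the upper density, and restrict to the unit ball. Lemma~\ref{lem:closed} gives a nonzero exceptional measure on a tangent cone at $x$.

We may thus assume that $X=\R^j\times Y$, where $Y$ is $\RCD(0,n-j)$ and $j\leq n-2$ is as large as possible. If $j=n-2$, every ball is $\delta$-split for every $\delta$, and (E1) and (E2) give $\sigma=0$. So $N=n-j\geq3$.

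Suppose that $Z\cap(\R^j\times Y_\infty)$ has positive measure. By Lemma~\ref{lem:line} and the splitting theorem~\cite{Gigli}, we can blow up at a point where every tangent cone splits $\R^{j+1}$. This contradicts the choice of $j$.

Otherwise, by Egorov's theorem, we may assume that $r^{-n}\mm(B_r(x))$ converges uniformly on $Z$ to a finite positive limit. After a blow-up, every point in the support of the limit measure is the vertex of a volume cone, and hence of a metric cone~\cite{DG}. By cone splitting, the vertices form a Euclidean factor. It carries a nonzero measure satisfying (E1), so its dimension is at least $n-2$. This again contradicts the choice of $j$.
\end{proof}

\section{The integral bound and the limit measure}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\kappa=1$. Since $|\Ric|\dd V\leq\mu+\sqrt n\dd V$, it suffices to bound $\mu(B_1(p))$. Suppose that $\mu_i(B_1(p_i))\to\infty$, and let $\mu_i'$ be the restriction of $\mu_i$ to $B_1(p_i)$. The numbers
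\[
 K_i=\sup_{x,r}r^{2-n}\mu_i'(B_r(x))
\]
are finite and tend to infinity. Choose a ball of radius at most one on which the ratio is at least $K_i/2$, and rescale it to have radius one. Let $\sigma_i$ be the restriction of $\mu_i'/K_i$ to this ball. Then $\sigma_i$ satisfies (E1) and has mass at least $1/2$.

By (K3), a $\delta$-split ball has a $\Psi(\delta)$-splitting map on its tenfold enlargement. Proposition~\ref{prop:cover} gives (E2) for $\sigma_i$ up to measure $Cr^{n-2}/K_i$. By Lemma~\ref{lem:closed}, a subsequence converges to a nonzero exceptional measure. This contradicts Proposition~\ref{prop:zero}. The assertion about $\mathcal Q_{g,p}$ follows by applying \eqref{eq:main} to $R^{-2}g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Consider a $\delta$-split ball of $X$, rescaled to a unit ball $B$. Apply Proposition~\ref{prop:cover} on the manifolds $M_i$. Let $\mathcal U$ be the union of the closed limit balls, constructed as in Lemma~\ref{lem:closed}.

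\smallskip\noindent\emph{The size of $\mathcal S$.} Let $y_i\to y\in B\setminus\mathcal U$. By collapse and the last assertion of Proposition~\ref{prop:cover}, for each $k$ we have $y_i\in G_k$ when $i$ is large. By \eqref{eq:osc} and \eqref{eq:stop}, the Gram matrix on $B_{r_k}(y_i)$ has mean close to $I$ and mean oscillation $\lesssim k^{-1/20}$. Every tangent cone at $y$ is therefore a model $\R^{n-2}\times Y$ with $\dim Y\leq1$.

Suppose that for some $r_k\leq\eta$, infinitely many $y_i$ are not terminal at scale $r_k$. By \eqref{eq:scale}, every tangent cone at $y$ then has $\ell\geq1/2$. The set of tangent cones is invariant under rescaling, so they all equal $\R^{n-1}$. Consequently the points of $\mathcal S\cap B\setminus\mathcal U$ are limits of terminal points at every scale. Lemma~\ref{lem:pack} gives
\begin{equation}\label{eq:rest}
 \HH^{n-2}(\mathcal S\cap B\setminus\mathcal U)\lesssim1.
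\end{equation}
If the first assertion failed, then by~\cite{How} and the density theorem there would be compact subsets of the sets $\mathcal S$, in unit balls of a sequence of such spaces, with finite density ratios and with finite $\HH^{n-2}$-measures tending to infinity. Repeat the preceding proof with these measures in place of $\mu_i'$, using \eqref{eq:rest}. This gives a nonzero exceptional measure, which is impossible.

\smallskip\noindent\emph{The limit measure.} Under collapse, it suffices to consider a weak limit $\sigma$ of the $\mu_i$. Theorem~\ref{thm:main} gives $\sigma(B_r(x))\lesssim r^{n-2}$ for $r\leq1$, so $\sigma\leq C(n)\HH^{n-2}$.

Let $y\in B\setminus\mathcal S$. At some small scale, $X$ is arbitrarily close to $\R^{n-1}$ near $y$. The nearby points of the sets $E$ from Proposition~\ref{prop:good} are then admissible and not terminal at that scale. By \eqref{eq:scale} and Lemma~\ref{lem:flat}, their $\mu_i$-measure tends to zero, because $v\to0$. The argument of Lemma~\ref{lem:closed} shows that, near $y$, the measure $\sigma$ is concentrated on $\mathcal U$. Hence the restriction of $\sigma$ to any bounded Borel subset of $X\setminus\mathcal S$ is a multiple of an exceptional measure. By Proposition~\ref{prop:zero}, it vanishes.
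\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} L. Ambrosio and S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem{CC96} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CC97} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{Cheng} H. Cheng, \emph{Unbounded normalized scalar curvature integrals in dimension four}, arXiv:2609.10323.
\bibitem{CM} T. Colding and W. Minicozzi, \emph{Ricci curvature and monotonicity for harmonic functions}, Calc. Var. Partial Differential Equations 49 (2014).
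\bibitem{DPS} V. Datar, V. Pingali and H. Seshadri, \emph{Positive bisectional curvature, Ricci mass, and the fundamental group}, arXiv:2610.09989.
\bibitem{DG} G. De Philippis and N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).
\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Gigli} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem{GV} N. Gigli and I. Y. Violo, \emph{Monotonicity formulas for harmonic functions in $\RCD(0,N)$ spaces}, arXiv:2101.03331.
\bibitem{HZ} T. Hao and J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{How} J. Howroyd, \emph{On dimension and on the existence of sets of finite positive Hausdorff measure}, Proc. London Math. Soc. 70 (1995).
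\bibitem{JL} W. Jiang and G. Liu, \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.
\bibitem{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem{KL} Y. Kitabeppu and S. Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem{LS} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022).
\bibitem{Naber} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020).
\bibitem{Pet} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).
\bibitem{Simon} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
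\bibitem{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\bibitem{Yang} B. Yang, \emph{On a problem of Yau regarding a higher dimensional generalization of the Cohn--Vossen inequality}, Math. Ann. 355 (2013).
\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a great geometer of the twentieth century, International Press, 1992.
\end{thebibliography}
\end{document}
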